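\documentclass[11pt]{amsart}

\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\eps}{\varepsilon}

\title[Inequivalent symplectic structures]{On inequivalent symplectic structures with the same Seiberg-Witten data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed simply-connected smooth 4-manifolds with arbitrarily many symplectic forms that are pairwise inequivalent under deformations and diffeomorphisms, although their cohomology classes and canonical classes are permuted by homeomorphisms preserving the Seiberg-Witten invariants. The divisibility of the canonical class can be prescribed. We also find a symplectic form $\omega$ on a homotopy $K3$ surface that is not equivalent to $-\omega$.
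\end{abstract}

\maketitle

\tableofcontents

This article is about the symplectic structures on a fixed closed smooth 4-manifold. Two symplectic forms are equivalent if a diffeomorphism carries one of them into the deformation class of the other. McMullen and Taubes \cite{McT} found a 4-manifold with inequivalent forms, and further simply-connected examples are due to Smith \cite{Smi}, Vidussi \cite{V1} and Hamilton \cite{H}. In all these examples the forms are told apart by their canonical classes, which either have different divisibilities or occupy different positions among the Seiberg-Witten basic classes. This leaves open whether anything else can distinguish two symplectic structures on the same simply-connected smooth manifold.

We show that something else can. Call two forms \emph{Seiberg-Witten equivalent} if a self-homeomorphism preserving the Seiberg-Witten invariants matches their cohomology classes and their canonical classes. Our main result, Theorem \ref{thm main} in Section \ref{sect construction}, gives simply-connected smooth 4-manifolds with arbitrarily many forms that are pairwise Seiberg-Witten equivalent and pairwise inequivalent. In Section \ref{sect examples} we realize this for every divisibility of the canonical class, both with $c_1^2=0$ and with $c_1^2>0$.

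The simplest case, treated in Section \ref{sect conjugate}, is that of the two forms $\omega$ and $-\omega$. Kharlamov and Kulikov \cite{KK} showed that they can be inequivalent on complex surfaces with infinite fundamental group. We show that they can be inequivalent on a homotopy $K3$ surface, and on a homotopy elliptic surface with any given $\chi_h$. We do not know of earlier simply-connected examples.

The forms are distinguished by a pseudoholomorphic torus. In Section \ref{sect tori} we observe that a torus which is the only curve in its homology class survives every deformation, together with its oriented isotopy class. This is the cobordism argument behind the Gromov invariants of Taubes \cite{T4}, applied before the curves are replaced by their number. In Section \ref{sect twisted} we produce such a torus whose complement has the fundamental group of a hyperbolic homology sphere. The homology sphere comes from a non-invertible knot, and by Mostow rigidity no diffeomorphism can reverse the torus. The remaining ingredients are known. The construction is a variant of the knot surgery of Fintushel and Stern \cite{FS2}, the change of sign on one summand of a fibre sum is taken from \cite{Smi, H}, and knotted symplectic tori in the fibre class of a homotopy elliptic surface have been studied in \cite{EP, V2}.

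We do not settle the uniqueness question in its strongest form \cite{Sal}, which asks for cohomologous symplectic forms on a closed 4-manifold that are not symplectomorphic. Our forms are cohomologous only after a homeomorphism. Corollary \ref{cor alternative} shows that such an example exists if a single isometry of the intersection form, invisible to the Seiberg-Witten invariants, is induced by a diffeomorphism. The recently found non-isotopic forms on ruled surfaces and on the 4-torus (see \cite{Tor} and the work of Lin, Wu, Xie and Zhang cited there) concern a different relation, in which diffeomorphisms are not allowed.

\section{Equivalence of symplectic structures}\label{sect equivalence}

All manifolds are oriented and symplectic forms induce the given orientation. On a closed 4-manifold we identify second homology and cohomology. The canonical class of $\omega$ is denoted by $K_\omega$.

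\begin{defn}
Two symplectic forms $\omega,\omega'$ on a closed 4-manifold $X$ are \emph{equivalent} if there is a diffeomorphism $f$ of $X$ such that $\omega$ and $f^*\omega'$ are joined by a path of symplectic forms.
\end{defn}

Let $X$ be closed and simply-connected with $b_2^+>1$. Fix an orientation of the maximal positive definite subspaces of $H^2(X;\R)$ and write the Seiberg-Witten invariant as an element of the group ring,
\begin{equation*}
\SW_X=\sum_L \SW_X(L)\,e^L\in\Z[H^2(X;\Z)].
\end{equation*}
For an isometry $\phi$ of $H^2(X;\Z)$ let $s(\phi)=\pm1$ record whether $\phi$ preserves this orientation. We say that $\phi$ \emph{preserves the Seiberg-Witten invariants} if
\begin{equation*}
\SW_X(\phi L)=s(\phi)\,\SW_X(L)\quad\mbox{for all $L$.}
\end{equation*}
Every isometry induced by an orientation preserving diffeomorphism has this property.

\begin{defn}\label{defn SW equivalent}
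The forms $\omega,\omega'$ are \emph{Seiberg-Witten equivalent} if there is an orientation preserving homeomorphism $h$ of $X$ such that $h^*$ preserves the Seiberg-Witten invariants, $h^*[\omega']=[\omega]$ and $h^*K_{\omega'}=K_\omega$.
\end{defn}

Equivalent forms become Seiberg-Witten equivalent after one of them is deformed. We need the following results of Taubes \cite{T1, T2, T3}.

\begin{thm}\label{thm Taubes}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $b_2^+>1$.
\begin{itemize}
\item The class $K_\omega$ is basic, and $L\cdot[\omega]<K_\omega\cdot[\omega]$ for every other basic class $L$.
\item For every compatible almost complex structure $J$, the class $K_\omega$ is a (possibly empty) sum of classes of $J$-holomorphic curves.
\end{itemize}
\end{thm}

By the first part, the condition on the canonical classes in Definition \ref{defn SW equivalent} follows from the other two conditions. Every isometry is induced by a homeomorphism \cite{Fr}. To prove Seiberg-Witten equivalence it is therefore enough to find an isometry that preserves the Seiberg-Witten invariants and takes $[\omega']$ to $[\omega]$.

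\section{Pseudoholomorphic tori under deformations}\label{sect tori}

We use positivity of intersections, the adjunction formula, transversality for simple curves and Gromov compactness as in \cite{MS, W}. The first step is to exclude bubbling.

\begin{lem}\label{lem no spheres}
Let $(X,\omega)$ be a closed simply-connected symplectic 4-manifold satisfying one of the following conditions:
\begin{enumerate}
\item $(X,\omega)$ is minimal and $b_2^+>1$.
\item $K_\omega^2=0$ and $K_\omega$ is divisible by an integer greater than $1$.
\end{enumerate}
If $J$ is compatible with a form in the deformation class of $\omega$, then every simple $J$-holomorphic sphere has $c_1\leq 0$.
\end{lem}

\begin{proof}
Both conditions are invariant under deformation. Let $B$ be the class of a simple sphere with $c_1(B)\geq 1$. The adjunction formula gives $B^2\geq c_1(B)-2\geq -1$. If $B^2=-1$, the sphere is embedded and exceptional, which both conditions exclude. Hence $B^2\geq 0$.

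In the first case $B$ intersects every $J$-holomorphic curve non-negatively, so $K_\omega\cdot B\geq 0$ by Theorem \ref{thm Taubes}. This is a contradiction. In the second case $c_1(B)\geq 2$, and $X$ is rational or ruled by McDuff's theorem on immersed spheres \cite{McD}. But $X$ is minimal and simply-connected, so this would imply $K_\omega^2>0$.
\end{proof}

Let $\Mbar(A,J)$ be the space of stable $J$-holomorphic maps of arithmetic genus one in the class $A$, modulo reparametrization. An embedded torus in this space is called \emph{regular} if its normal Cauchy-Riemann operator is surjective.

\begin{prop}\label{prop persistence}
Let $\omega_t$, $t\in[0,1]$, be a path of symplectic forms on $X$, with $\omega_0$ as in Lemma \ref{lem no spheres}, and let $J_0,J_1$ be compatible with $\omega_0,\omega_1$. Let $A$ be an indivisible class with $A^2=K_{\omega_0}\cdot A=0$. Suppose that $\Mbar(A,J_0)$ consists of a single regular embedded torus $C_0$, and that $\Mbar(A,J_1)$ is either empty or consists of a single regular embedded torus $C_1$. Then the second alternative holds, and $C_0$ is ambient isotopic to $C_1$ as an oriented surface.
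\end{prop}

\begin{proof}
Join $J_0$ to $J_1$ by a path $J_t$ of $\omega_t$-compatible structures. For a generic choice, the parametrized moduli spaces of simple curves of genus $0$ and $1$ are cut out transversely over $0<t<1$. For spheres in a class $B$ their dimension is $2c_1(B)-1$, so a simple sphere can occur only if $c_1(B)\geq 1$. By Lemma \ref{lem no spheres} there are no non-constant $J_t$-holomorphic spheres for $0<t<1$.

Let $\mathcal{M}$ be the union of the spaces $\Mbar(A,J_t)$ for $t\in[0,1]$. It is compact. A stable map of genus one with singular domain has a non-constant sphere component, hence all elements of $\mathcal{M}$ have smooth domain. They are simple because $A$ is indivisible, and embedded by the adjunction formula. Their index is $-2K_{\omega_0}\cdot A=0$. Thus $\mathcal{M}$ is a compact 1-manifold with boundary $\Mbar(A,J_0)\sqcup\Mbar(A,J_1)$. The arc starting at $C_0$ has a second end, which must be $C_1$. This arc is a smooth family of embedded oriented tori, and it extends to an ambient isotopy.
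\end{proof}

\section{A twisted knot surgery}\label{sect twisted}

Let $\kappa$ be the knot $8_{17}$. It is hyperbolic, fibred of genus $3$ and not invertible \cite{Ka}. Denote its exterior by $E_\kappa$ and its meridian and longitude by $m$ and $\ell$. Let $Y_p$ be the result of $1/p$-surgery on $\kappa$, so that
\begin{equation*}
\pi_1(Y_p)=\pi_1(E_\kappa)/\langle\!\langle m\ell^p\rangle\!\rangle .
\end{equation*}
The longitude $\ell$ is homotopic in $Y_p$ to the core $\gamma$ of the surgery. By the hyperbolic Dehn surgery theorem \cite{Th2} there is a number $p_0\geq 2$ such that for $p\geq p_0$ the manifold $Y_p$ is hyperbolic and $\gamma$ is a simple closed geodesic. From now on we assume $p\geq p_0$.

\begin{lem}\label{lem group}
No automorphism of $\pi_1(Y_p)$ takes $\ell^p$ to a conjugate of $\ell^{-p}$.
\end{lem}

\begin{proof}
By Mostow rigidity such an automorphism is induced by an isometry of $Y_p$. The geodesic representing $\ell^p$ is the $p$-fold cover of $\gamma$, so the isometry maps $\gamma$ to itself and reverses its direction. It therefore restricts to a homeomorphism of $E_\kappa$. On the boundary this homeomorphism preserves, up to sign, the null-homologous slope $\ell$ and the filling slope $m+p\ell$. Since $\gamma$ is reversed, $\ell$ goes to $-\ell$.

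If $m+p\ell$ goes to $-(m+p\ell)$, then $m$ goes to $-m$. In this case the homeomorphism preserves the orientation and extends to an inversion of $\kappa$ in $S^3$. Otherwise $m$ goes to $m+2p\ell$, so a non-trivial surgery on $\kappa$ yields $S^3$. The first case contradicts the choice of $\kappa$ and the second contradicts \cite{GL}.
\end{proof}

Fix $n\geq 1$. Take an elliptic surface $E(n)$ whose singular fibres are all irreducible and nodal, and perform a logarithmic transformation of multiplicity $p$ on a smooth fibre. The result is a simply-connected K\"ahler surface $V=E(n)_p$ with K\"ahler form $\omega_V$. If $C$ is the multiple fibre and $F$ a general fibre, then
\begin{equation*}
[F]=p[C],\qquad K_V=((n-1)p-1)[C],
\end{equation*}
and $[C]$ is indivisible \cite[Section 3.3]{GS}. The holomorphic normal bundle of $C$ has order $p$ \cite[Lemma III.8.3]{BHPV}. Choose two general fibres $F_1$ and $F_2$.

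Let $M_\kappa$ be the $0$-surgery on $\kappa$. The manifold $S^1\times M_\kappa$ is a surface bundle over the torus, and it has a symplectic form for which the section $T_\kappa=S^1\times m$ is symplectic \cite{Th1}. The meridian of $T_\kappa$ is $\ell$. We frame $T_\kappa$ by the push-off $S^1\times(m+p\ell)$ and $F_1$ by the nearby fibres. The symplectic sum can be formed with any choice of framings \cite[Theorem 1.4]{Go}, and we get a symplectic manifold
\begin{equation*}
(Z,\omega_Z)=V\#_{F_1=T_\kappa}(S^1\times M_\kappa).
\end{equation*}
Thus $Z=Z(n,p)$ arises from $V$ by replacing a neighbourhood of $F_1$ by $S^1\times E_\kappa$. The curve $\ell$ is glued to the meridian of $F_1$, and the fibres in the boundary are spanned by $S^1$ and $m+p\ell$. The twist by $p\ell$ is the only difference from the usual knot surgery. Since $S^1\times E_\kappa$ is a homology $T^2\times D^2$, the intersection forms of $Z$ and $V$ are identified, and the usual formula \cite{FS2} gives
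\begin{equation}\label{eq K of Z}
K_Z=K_V+6[F]=((n+5)p-1)[C].
\end{equation}

For the rest of this section let $X$ be either $Z$ itself or a generalized fibre sum of $Z$ along $F_2$ with a closed 4-manifold in which the complement of the gluing torus is simply-connected. Let $V^\circ$ be the complement in $V$ of small open fibred neighbourhoods of $F_1$ and $F_2$. Then
\begin{equation*}
X=(S^1\times E_\kappa)\cup V^\circ\cup Q,
\end{equation*}
where $Q$ is either $T^2\times D^2$ or simply-connected. In both cases the meridian of $F_2$ is null-homotopic in $Q$.

\begin{lem}\label{lem pi1}
The manifold $X$ is simply-connected. There is no orientation preserving diffeomorphism of $X$ that maps $C$ to itself and reverses the orientation of $C$.
\end{lem}

\begin{proof}
The complement of a neighbourhood of $C$ in $V^\circ$ is $E(n)$ with neighbourhoods of three general fibres removed. It fibres over a pair of pants, and the vanishing cycles kill the fundamental group of the fibre. Hence the projection identifies its fundamental group with
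\begin{equation*}
\langle x_0,x_1,x_2\mid x_0x_1x_2=1\rangle,
\end{equation*}
where $x_0,x_1,x_2$ encircle the images of $C,F_1,F_2$. The meridian of $C$ projects to $x_0^p$.

Attaching $Q$ kills $x_2$ and adds no generators. Attaching $S^1\times E_\kappa$ identifies $x_1^{\pm1}$ with $\ell$ and kills the loops $S^1$ and $m\ell^p$, which lie in a fibre. By van Kampen's theorem
\begin{equation*}
\pi_1(X\setminus C)\cong\pi_1(Y_p),
\end{equation*}
and the meridian of $C$ corresponds to $\ell^{\pm p}=m^{\mp1}$. This element normally generates the group, so $X$ is simply-connected. A diffeomorphism as in the statement would induce an automorphism of $\pi_1(X\setminus C)$ taking the meridian to a conjugate of its inverse, contrary to Lemma \ref{lem group}.
\end{proof}

We call a symplectic form on $X$ \emph{positive} or \emph{negative along $V^\circ$} if near $V^\circ$ it is a positive or negative constant multiple of $\omega_V$.

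\begin{lem}\label{lem unique torus}
The class $[C]\in H_2(X;\Z)$ is indivisible. If $\omega$ is positive along $V^\circ$, then there is a compatible $J$ such that $\Mbar([C],J)$ consists of the single regular torus $C$.
\end{lem}

\begin{proof}
Choose a closed surface $B$ in $V$ with $B\cdot C=1$. Then $B\cdot F=p$, so on each of the two boundary components of $V^\circ$ the boundary of $B\cap V^\circ$ is homologous to $p$ times the meridian. These meridians bound a Seifert surface $D_1$ in $E_\kappa$ and a chain $D_2$ in $Q$. We obtain a cycle
\begin{equation*}
\widehat B=(B\cap V^\circ)+pD_1+pD_2
\end{equation*}
in $X$, up to chains in $\partial V^\circ$. It satisfies $\widehat B\cdot C=1$, so $[C]$ is indivisible. Its intersection number with any cycle in $X\setminus V^\circ$ is divisible by $p$. Hence $[C]$ is not represented by a cycle in $X\setminus V^\circ$.

Let $J$ be a compatible structure that agrees near $V^\circ$ with the complex structure of $V$, and let $D$ be the image of an element of $\Mbar([C],J)$. Every fibre in $V^\circ$ is $J$-holomorphic and has self-intersection zero, so it intersects each irreducible component of $D$ non-negatively. Since $[C]\cdot[F]=0$, each component of $D$ either coincides with a given general fibre or is disjoint from it. The set $D$ is connected. Hence, if it meets a general fibre, it is equal to that fibre, and $[C]$ is a multiple of $[F]=p[C]$. This is impossible.

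In particular $D$ misses $\partial V^\circ$. By the first paragraph it lies in $V^\circ$, and therefore in a single nodal or multiple fibre. The nodal fibres are irreducible of class $[F]$, so $D=C$ and the map has degree one. A stable map of genus one and degree one onto a smooth torus is an isomorphism.

Finally, $J$ is integrable near $C$, so the normal operator is the Dolbeault operator of the normal bundle. This is a non-trivial line bundle of degree zero on a torus. Its first cohomology vanishes, and $C$ is regular.
\end{proof}

Combining the two lemmas with Section \ref{sect tori} we get:

\begin{prop}\label{prop key}
Let $\omega$ and $\omega'$ be symplectic forms on $X$ that are positive and negative along $V^\circ$, respectively. Suppose that $\omega$ satisfies one of the conditions in Lemma \ref{lem no spheres}. If $f$ is a diffeomorphism of $X$ with $f_*[C]=\pm[C]$, then $f^*\omega'$ is not in the deformation class of $\omega$.
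\end{prop}

\begin{proof}
Suppose that it is. Then $f$ preserves the orientation. Let $J$ and $J'$ be the structures that Lemma \ref{lem unique torus} provides for $\omega$ and $-\omega'$. Set $A=[C]$, $J_0=J$ and $J_1=f^*(-J')$. The structure $J_1$ is compatible with $f^*\omega'$, and $A^2=K_\omega\cdot A=0$.

If $f_*A=[C]$, then $A$ has negative area for $f^*\omega'$. Hence $\Mbar(A,J_1)$ is empty, which contradicts Proposition \ref{prop persistence}. If $f_*A=-[C]$, then $\Mbar(A,J_1)$ consists of the regular torus $f^{-1}(\overline C)$, where $\overline C$ is $C$ with the opposite orientation. Proposition \ref{prop persistence} gives a diffeomorphism $g$ isotopic to the identity that takes $C$ to $f^{-1}(\overline C)$ as an oriented surface. Then $f\circ g$ contradicts Lemma \ref{lem pi1}.
\end{proof}

We close the section by recalling how the Seiberg-Witten invariant changes under the three operations we use. Let $F$ be a fibre in a cusp neighbourhood, representing a non-zero class in a simply-connected 4-manifold with $b_2^+>1$. Up to an overall sign:
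\begin{itemize}
\item The fibre sum with $E(n)$ along $F$ multiplies $\SW$ by $(e^F-e^{-F})^n$, see \cite{MMS, FS2}.
\item A logarithmic transformation with multiple fibre $C$ multiplies $\SW$ by $(e^F-e^{-F})/(e^C-e^{-C})$, see \cite{FS1}.
\item Replacing a neighbourhood of $F$ by $S^1\times E_\kappa$, with any gluing that takes $\ell$ to the meridian of $F$, multiplies $\SW$ by $\Delta(e^{2F})$. Here $\Delta$ is the symmetrized Alexander polynomial of $\kappa$.
\end{itemize}
The third formula is stated in \cite{FS2} for tori with simply-connected complement. In general it follows from the product formula along 3-tori \cite{T5}, because by \cite{MT} the relative invariant of $S^1\times E_\kappa$ is $\Delta(e^{2F})$ times that of $T^2\times D^2$.

\section{Symplectic forms that are inequivalent to their negatives}\label{sect conjugate}

The manifold $Z(n,p)$ is simply-connected and has the intersection form of $E(n)_p$, so it is a homotopy elliptic surface with $\chi_h=n$. For odd $p$ it is homeomorphic to $E(n)$.

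\begin{thm}\label{thm conjugate}
For every $n\geq 1$ there is a 4-manifold $Z$ homeomorphic to $E(n)$ with a symplectic form $\omega$ that is not equivalent to $-\omega$. For $n\geq 2$ the form can be chosen so that $\omega$ and $-\omega$ are Seiberg-Witten equivalent.
\end{thm}

\begin{proof}
Let $Z=Z(n,p)$ with $p\geq p_0$ odd. The forms $\omega_Z$ and $-\omega_Z$ are positive and negative along $V^\circ$, and their canonical classes are $K_Z$ and $-K_Z$. By equation \eqref{eq K of Z} the second condition of Lemma \ref{lem no spheres} holds, and a diffeomorphism realizing an equivalence would take $[C]$ to $-[C]$. Proposition \ref{prop key} shows that there is no such diffeomorphism.

Now let $n\geq 2$ and let $\omega$ be a small deformation of $\omega_Z$ with rational cohomology class. All basic classes of $Z$ are multiples of $[C]$, and $\SW_Z(-L)=(-1)^n\SW_Z(L)$. Since $b_2^+$ is odd, $s(-\mathrm{id})=-1$. If $n$ is odd, the isometry $-\mathrm{id}$ therefore preserves the Seiberg-Witten invariants and takes $[-\omega]$ to $[\omega]$.

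If $n$ is even, the intersection form is even. The classes $[\omega]$ and $[C]$ span a non-degenerate plane. Its orthogonal complement in $H^2(Z;\Z)$ is indefinite of rank at least $20$, with discriminant group generated by two elements. By \cite[Corollary 1.13.5]{Ni} it contains a hyperbolic plane as an orthogonal summand. Let $r$ be $-1$ on this hyperbolic plane and $+1$ on its orthogonal complement in $H^2(Z;\Z)$. Then $r$ fixes $[\omega]$ and $[C]$ and $s(r)=-1$. Hence $-r$ preserves the Seiberg-Witten invariants and takes $[-\omega]$ to $[\omega]$.
\end{proof}

In particular, no form in the deformation class of $\omega$ admits an anti-symplectic diffeomorphism, let alone a real structure.

\section{Construction of inequivalent symplectic structures}\label{sect construction}

Recall that the nucleus $N(2)$ is a regular neighbourhood of a cusp fibre and a section in the $K3$ surface. Its boundary is a homology sphere. Its second homology is spanned by a general fibre and a sphere of self-intersection $-2$ that meets the fibre once.

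Let $(M,\omega_M)$ be a closed, simply-connected, minimal symplectic 4-manifold with $b_2^+>1$. Suppose that $M$ contains pairwise disjoint nuclei $N_1,\dotsc,N_k$ with Lagrangian general fibres $T_1,\dotsc,T_k$. Orient the tori and denote the dual spheres by $S_i$. Fix $n\geq 1$ and distinct primes $p_1,\dotsc,p_k$, which will be taken sufficiently large. We form the smooth manifold
\begin{equation*}
X=M\#_{T_1=F_2}Z(n,p_1)\#\dotsb\#_{T_k=F_2}Z(n,p_k),
\end{equation*}
where the gluings match the fibres on both sides. Let $C_i$ and $V_i^\circ$ be the multiple fibre and the elliptic part in the $i$-th summand.

Attach the summands one at a time, in any order. At each step the sphere $S_i$ shows that the complement of the next torus $T_i$ is simply-connected, and Lemma \ref{lem pi1} shows that the result is simply-connected. Hence $X$ is simply-connected and Section \ref{sect twisted} applies to each of the summands. The invariants are
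\begin{align*}
c_1^2(X)&=c_1^2(M)\\
\sigma(X)&=\sigma(M)-8nk.
\end{align*}

Let $M_0$ be the complement of the nuclei in $M$ and $W_i$ the part of $X$ that replaces $N_i$. These pieces meet along homology spheres, so there is an orthogonal splitting
\begin{equation}\label{eq splitting}
H^2(X;\Z)=H^2(M_0;\Z)\oplus H^2(W_1;\Z)\oplus\dotsb\oplus H^2(W_k;\Z),
\end{equation}
with $[C_i]\in H^2(W_i;\Z)$ and $b_2^+(W_i)=2n+1$. The classes $[T_i]$ and $[T_i]+[S_i]$ are represented in $M$ by tori of self-intersection zero. By the adjunction inequality \cite{KM} all basic classes of $M$ vanish on them, and so lie in $H^2(M_0;\Z)$. With $t_i=e^{C_i}$, the formulas at the end of Section \ref{sect twisted} give
\begin{equation}\label{eq SW}
\SW_X=\pm\SW_M\prod_{i=1}^kP_i(t_i),\qquad
P_i(t)=\frac{(t^{p_i}-t^{-p_i})^{n+1}}{t-t^{-1}}\,\Delta(t^{2p_i}).
\end{equation}
The Laurent polynomial $P_i$ satisfies $P_i(t^{-1})=(-1)^nP_i(t)$, and its top degree is
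\begin{equation*}
c_i=(n+7)p_i-1.
\end{equation*}

\begin{lem}\label{lem classes fixed}
If the primes $p_i$ are sufficiently large, then every orientation preserving diffeomorphism $f$ of $X$ satisfies $f_*[C_i]=\pm[C_i]$ for all $i$.
\end{lem}

\begin{proof}
The group ring $\Z[H^2(X;\Z)]$ has unique factorization, and $f$ induces an automorphism of it that fixes $\SW_X$ up to sign. Let $\Phi$ be the cyclotomic polynomial of order $p_i$. Since $[C_i]$ is indivisible, $\Phi(t_i)$ is a prime factor of $\SW_X$. Hence so is $\Phi(e^A)$, where $A=f_*[C_i]$. It divides one of the factors in equation \eqref{eq SW}.

If it divides $\SW_M$, then the Newton polytope of $\SW_M$ contains two lattice points whose difference is $(p_i-1)A$. This is impossible for large $p_i$. Thus $\Phi(e^A)$ divides some $P_j(t_j)$. Comparing Newton polytopes gives $A=\pm[C_j]$, and a primitive $p_i$-th root of unity $\zeta$ is a zero of $P_j$. If $j\neq i$, then $\zeta^{2p_j}$ is again a primitive $p_i$-th root of unity and has to be a zero of $\Delta$. But $\Delta$ has only six zeros, so this cannot happen for $p_i>7$.
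\end{proof}

We now define the symplectic forms, one for each sign vector $\eps\in\{\pm1\}^k$.

\begin{lem}\label{lem forms}
There are classes $a_0\in H^2(M_0;\R)$ and $a_i\in H^2(W_i;\R)$ and minimal symplectic forms $\omega_\eps$ on $X$ such that $\eps_i\omega_\eps$ is positive along $V_i^\circ$ for all $i$, and
\begin{equation*}
[\omega_\eps]=a_0+\sum_{i=1}^k\eps_ia_i.
\end{equation*}
The class $a_0$ is the restriction of $[\omega_M]$.
\end{lem}

\begin{proof}
Choose a closed 2-form $\eta_i$ supported in $N_i$ and Poincar\'e dual to $S_i$, with $S_i\cdot T_i=1$. As in \cite[Lemma 1.6]{Go} we can assume that it restricts to an area form on $T_i$. For small $\delta>0$ the form
\begin{equation*}
\omega_M+\delta\sum_i\eps_i\eta_i
\end{equation*}
is symplectic and gives $T_i$ the signed area $\eps_i\delta$. Scale the form on $Z(n,p_i)$ so that $F_2$ has area $\delta$, multiply it by $\eps_i$, and form the symplectic sums. A change of $\eps_i$ reverses the symplectic orientation on both $T_i$ and $F_2$, so the same smooth gluing serves for both signs, cf.~\cite[Section 8]{H}. We obtain forms $\omega_\eps$ on $X$.

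By Usher's theorem \cite{U}, a symplectic sum along tori is minimal if neither summand is a sphere bundle and neither contains an exceptional sphere disjoint from the torus. This applies to all our sums: $M$ is minimal, $S^1\times M_\kappa$ is aspherical, and the canonical classes of $V$ and $Z$ are rational multiples of the fibre class.

It remains to adjust the cohomology classes. On $M_0$ the class of $\omega_\eps$ is that of $\omega_M$. The piece $W_i$ is the union of $N_i\setminus\nu T_i$ and $Z(n,p_i)\setminus\nu F_2$ along a 3-torus. On each of these two parts the class of $\eps_i\omega_\eps$ is independent of $\eps$. This is clear for the second part. For the first it holds because every cycle in $N_i\setminus\nu T_i$ is homologous in $N_i$ to a multiple of the Lagrangian torus $T_i$. By the Mayer-Vietoris sequence, the classes $\eps_i[\omega_\eps]$ on $W_i$ differ from one another by elements in the image of $H^1(T^3;\R)$.

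In the neck $T^2\times(\mbox{annulus})$ there are coordinates in which
\begin{equation*}
\eps_i\omega_\eps=\delta\,d\theta_1\wedge d\theta_2+r\,dr\wedge d\varphi .
\end{equation*}
Let $\rho(r)$ be a non-decreasing function that goes from $0$ to $1$ inside the neck. The image of $H^1(T^3;\R)$ consists of the classes of the forms
\begin{equation*}
\beta=d\rho\wedge(u\,d\theta_1+v\,d\theta_2+w\,d\varphi),\qquad u,v,w\in\R,
\end{equation*}
and $d\rho\wedge d\varphi$ is Poincar\'e dual to a positive multiple of $T_i$. We have $\beta\wedge\beta=0$, and $\beta\wedge\eps_i\omega_\eps\geq 0$ if $w\geq 0$. Hence adding $\beta$ to $\eps_i\omega_\eps$ is a deformation through symplectic forms for all $u,v$ and all $w\geq 0$. Taking the coefficients $w$ large enough, we can make the finitely many classes $\eps_i[\omega_\eps]$ on $W_i$ equal to a single class $a_i$. These deformations do not change the forms near $V_i^\circ$.
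\end{proof}

We can now state the main theorem.

\begin{thm}\label{thm main}
Let $M$ be a closed, simply-connected, minimal symplectic 4-manifold with $b_2^+>1$ that contains $k$ disjoint nuclei $N(2)$ with Lagrangian general fibres. Let $n\geq 1$ and let $p_1,\dotsc,p_k$ be distinct and sufficiently large primes. Then the simply-connected smooth 4-manifold $X$ carries $2^k$ symplectic forms $\omega_\eps$, $\eps\in\{\pm1\}^k$, with the following properties:
\begin{enumerate}
\item The forms $\omega_\eps$ are pairwise inequivalent.
\item If $n$ is odd, they are pairwise Seiberg-Witten equivalent. If $n$ is even, this holds for the $2^{k-1}$ forms with $\eps_1\dotsm\eps_k=1$.
\item Their canonical classes are $K_M+\sum_i\eps_ic_i[C_i]$. The divisibility of each of them is the greatest common divisor of $c_1,\dotsc,c_k$ and the divisibility of $K_M$.
\end{enumerate}
\end{thm}

\begin{proof}
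Suppose that $\eps\neq\eps'$. After exchanging the two vectors we can assume that $\eps_i=1$ and $\eps_i'=-1$ for some $i$. A diffeomorphism realizing an equivalence between $\omega_\eps$ and $\omega_{\eps'}$ preserves the orientation, and hence preserves $[C_i]$ up to sign by Lemma \ref{lem classes fixed}. The form $\omega_\eps$ satisfies the first condition of Lemma \ref{lem no spheres}. This contradicts Proposition \ref{prop key} for the $i$-th summand and proves (1).

Let $\phi$ be the isometry of the splitting \eqref{eq splitting} that is the identity on $H^2(M_0;\Z)$ and multiplication by $\eps_i\eps_i'$ on $H^2(W_i;\Z)$. By Lemma \ref{lem forms} it takes $[\omega_{\eps'}]$ to $[\omega_\eps]$. Let $q$ be the number of places in which $\eps$ and $\eps'$ differ. Equation \eqref{eq SW} shows that $\phi$ multiplies $\SW_X$ by $(-1)^{nq}$. Since $b_2^+(W_i)$ is odd, $s(\phi)=(-1)^q$. The two signs agree if $n$ is odd or $q$ is even. This proves (2).

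By Theorem \ref{thm Taubes} the canonical class of $\omega_\eps$ is the basic class with the largest pairing with $[\omega_\eps]$. The area of $C_i$ has sign $\eps_i$, so equation \eqref{eq SW} gives the formula in (3). The claim about the divisibility follows from the splitting \eqref{eq splitting}, because each $[C_i]$ is indivisible.
\end{proof}

\section{Examples of inequivalent symplectic structures}\label{sect examples}

\begin{ex}
The elliptic surface $E(l)$ with $l\geq 2$ contains $2(l-1)$ disjoint nuclei whose fibres are Lagrangian rim tori \cite[Section 8]{H}. With $n=1$ we obtain a homotopy elliptic surface with $\chi_h=3l-2$ that carries $4^{l-1}$ symplectic forms which are pairwise inequivalent and pairwise Seiberg-Witten equivalent.
\end{ex}

The same phenomenon occurs for every divisibility and for every value of $c_1^2$ reached by the constructions in \cite[Sections 4, 6 and 7]{H}.

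\begin{thm}\label{thm geography}
For all integers $d,N\geq 1$ there is a constant $\sigma_0$ with the following property. Let $t\geq 0$ and $\sigma\leq\sigma_0$ be integers, where $\sigma$ is divisible by $8$ if $d$ is odd and by $16$ if $d$ is even. Then there is a closed simply-connected smooth 4-manifold $X$ with signature $\sigma$ and
\begin{equation*}
c_1^2(X)=\begin{cases}8td^2&\mbox{if $d$ is odd}\\ 2td^2&\mbox{if $d$ is even}\end{cases}
\end{equation*}
that carries $2^N$ symplectic forms which are pairwise inequivalent and pairwise Seiberg-Witten equivalent, and whose canonical classes have divisibility $d$.
\end{thm}

\begin{proof}
Set $k=N+1$. Let $n=1$ if $d$ is odd and $n=6d-6$ if $d$ is even. In both cases $n+7$ is coprime to $d$. Write $\sigma=-8(l+nk)$ and choose $\sigma_0$ so that $l\geq k+2$. If $d$ is even, then $n$ and $l$ are even.

In \cite[Sections 4, 6 and 7]{H} a simply-connected symplectic manifold $M$ is constructed with signature $-8l$, with the required value of $c_1^2$ and with canonical class of divisibility $d$. It is obtained from $E(l)$ or $E(l)_2$ by symplectic sums with surface bundles, and is minimal by \cite{U}. The construction uses only one of the $l-1$ families of rim tori, so $M$ still contains $l-2\geq k$ disjoint nuclei with Lagrangian fibres \cite[Section 9]{H}.

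By Dirichlet's theorem there are arbitrarily large distinct primes $p_i$ with $(n+7)p_i\equiv 1$ mod $d$. Then $d$ divides all $c_i$, and the forms in Theorem \ref{thm main} with $\eps_1\dotsm\eps_k=1$ have the stated properties.
\end{proof}

For even $d$ these are all the values of $c_1^2$ and $\sigma\leq\sigma_0$ that a simply-connected symplectic 4-manifold with canonical class divisible by $d$ can have, by \cite[Section 1]{H} and Rochlin's theorem.

Finally we relate the examples to the uniqueness question from the introduction.

\begin{cor}\label{cor alternative}
There is a homotopy $K3$ surface $Z$ for which at least one of the following statements is true:
\begin{enumerate}
\item $Z$ carries two cohomologous symplectic forms with the same canonical class that are not equivalent, and in particular not symplectomorphic.
\item There is an isometry of $H^2(Z;\Z)$ that preserves the Seiberg-Witten invariants and is not induced by any diffeomorphism.
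\end{enumerate}
\end{cor}

\begin{proof}
Take $Z$ and $\omega$ from Theorem \ref{thm conjugate} with $n=2$, and let $h$ be the homeomorphism realizing the Seiberg-Witten equivalence of $\omega$ and $-\omega$. If $h^*=f^*$ for a diffeomorphism $f$, then $\omega$ and $f^*(-\omega)$ are as in (1). Otherwise $h^*$ is as in (2).
\end{proof}

The same alternative holds for the manifolds in Theorem \ref{thm geography}. We could not decide which of the two statements is true.

\begin{quest}
Does the homotopy $K3$ surface $Z(2,p)$ admit an orientation preserving diffeomorphism that takes $[C]$ to $-[C]$?
\end{quest}

By Lemma \ref{lem pi1} such a diffeomorphism could not map the torus $C$ to itself. By Theorem \ref{thm conjugate} it would produce two inequivalent symplectic forms with the same canonical class.

\end{document}
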